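\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfJ}{\mathsf{J}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cory}[thm]{Corollary}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
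\numberwithin{equation}{section}

\title[Convergence to equilibrium at every density]{Convergence to equilibrium at every density for spatial population dynamics with detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Bolker--Pacala--Dieckmann--Law model on $\R^d$ under detailed balance, with a bounded measurable kernel of finite range. In every dimension and at every density, we prove that a non-empty population spreads at positive speed and converges to the Poisson equilibrium, in total variation on a linearly growing ball. This determines all stationary laws, and shows that the mixing time in a cube is of the order of its side.

The theorem also covers the Fredrickson--Andersen one-spin facilitated model. There it gives the conjectured convergence to equilibrium for all values of the parameter, at an exponential rate. The main tool is a localized energy-dissipation inequality, applied to the dynamics conditioned to leave a region empty.
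\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about an individual-based model in spatial ecology is whether a few founders will fill their habitat and settle into a statistical equilibrium. The standard test case is the Bolker--Pacala--Dieckmann--Law (BPDL) model \cite{BP97,DL00}, in which individuals disperse offspring and die through competition. Competition destroys monotonicity, so the usual comparison arguments are unavailable. For this model and its variants, survival, spread and convergence have been studied mainly for weak competition, that is, at high density \cite{Eth04,BD07,MP24}.

When dispersal and competition are in detailed balance, Fournier and M\'el\'eard \cite{FM04} showed that a Poisson measure is an equilibrium. Hoeksema and Tse \cite{HT23} proved that the forward Kolmogorov equation is then a generalized gradient flow of the relative entropy, and used its energy-dissipation principle to take the large-population limit; see also \cite{HHT24}. Their theory requires a reference measure of finite mass, and they point out that the $\sigma$-finite case calls for new estimates. On $\R^d$ the relative entropy of a finite population is infinite at all times. Moreover, the empty configuration is a second equilibrium. One has to exclude that the population moves off to infinity and leaves empty space behind.

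This obstacle is well known for kinetically constrained lattice models. The simplest of them is the one-spin facilitated model (FA-1f) of Fredrickson and Andersen \cite{FA84}, with equilibrium density $q$ of facilitating sites. It is conjectured to converge to equilibrium for every $q>0$, as soon as one such site is present initially; see Martinelli, Shapira and Toninelli \cite{MST25}. Blondel, Cancrini, Martinelli, Roberto and Toninelli \cite{BCMRT13} proved convergence for $q>1/2$, from initial data without large holes. Exponential convergence and front motion are known for large $q$ \cite{MV19,BDT19,HaT24}. For the related biased annihilating branching process \cite{NS93}, duality gives results at all parameter values \cite{MST25}.

In this work we prove convergence to equilibrium for all these models, at every density and in every dimension. Neither monotonicity nor duality is used. To our knowledge, this is the first such result for the BPDL model and for FA-1f, even on the line.

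\medskip
\paragraph{\textbf{Outline}} The remainder of this section describes the setting, the method and the results. Section \ref{s:ps} contains a priori estimates and the construction in infinite volume. Section \ref{s:edp} is the core of the paper: it establishes the local energy-dissipation inequality and deduces that empty regions are invaded. The main results are proved in Section \ref{s:conv}. A reduction from continuous space to finitely many sites is deferred to Appendix \ref{s:disc}.

\subsection{Population dynamics in an unbounded habitat}

Divide $\R^d$ into the \emph{cells} $\calT_z:=z+[0,1)^d$, $z\in\Z^d$. We identify a cell with its label, write $|\cdot|$ for the maximum norm, and set $B(z,r):=\{y\in\Z^d:|y-z|\le r\}$. Two cells are \emph{neighbours} if they share a face. A configuration is a locally finite set $\eta\subset\R^d$, and $N_z(\eta)$ is its number of particles in $\calT_z$. A set of cells is \emph{occupied} if it contains a particle, and \emph{empty} otherwise.

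Given a reference measure $\gamma$ and a measurable rate $\kappa\ge0$, consider the generator
\begin{equation}\label{eq:gen}
\begin{aligned}
(QF)(\eta)&=\int_{\R^d\setminus\eta}\kappa(x,\eta)\big(F(\eta\cup\{x\})-F(\eta)\big)\gamma(\dd x)\\
&\qquad+\sum_{x\in\eta}\kappa(x,\eta\setminus\{x\})\big(F(\eta\setminus\{x\})-F(\eta)\big).
\end{aligned}
\end{equation}
Detailed balance is the fact that the same $\kappa$ governs births and deaths.

\begin{assu}\label{assu}
There are $A\ge1$ and an integer $R\ge2$ such that, for all $z\in\Z^d$:
\begin{enumerate}[label=(\roman*)]
\item $A^{-1}\le\gamma(\calT_z)\le A$. Either $\gamma$ has no atoms (continuum case), or it consists of one atom in each cell (lattice case).
\item For $x\in\calT_z\setminus\eta$, the rate $\kappa(x,\eta)$ depends on $\eta$ only through the cells of $B(z,R)$, and
\[
A^{-1}\big(N_z(\eta)+1_{\{z\text{ has an occupied neighbour}\}}\big)\le\kappa(x,\eta)\le A\sum_{y\in B(z,R)}N_y(\eta).
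\]
\end{enumerate}
\end{assu}

In the continuum case the reversible measure $\Pi$ is the Poisson measure with intensity $\gamma$. If $\gamma$ is atomic, particles live on the atoms, and under $\Pi$ these are occupied independently with odds $\gamma(\{x\})$. We have three examples in mind.
\begin{itemize}
\item \emph{The BPDL model of \cite{HT23} on $\R^d$.} A particle at $y$ gives birth in $\dd x$ at rate $c(x,y)\,\dd x$, and kills another particle at $x$ at rate $c(x,y)/n$. Thus $\gamma=n\,\dd x$ and $\kappa(x,\eta)=n^{-1}\sum_{y\in\eta}c(x,y)$. Let $c$ be bounded, measurable, of finite range, and bounded away from zero for $0<|x-y|<r_0$. After rescaling space, Assumption \ref{assu} holds for \emph{every} $n>0$.
\item \emph{FA-1f.} Here $\gamma=\frac q{1-q}\sum_z\delta_z$, and $\kappa(z,\eta)$ is $1-q$ if $z$ has an occupied neighbour and $0$ otherwise.
\item \emph{The biased annihilating branching process.} Here $\gamma=\lambda\sum_z\delta_z$, and $\kappa(z,\eta)$ is the number of occupied neighbours of $z$.
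\end{itemize}
A configuration is \emph{tempered} if, for one and hence for all $z$,
\[
W_z(\eta):=\sum_{y\in\Z^d}(1+|y-z|)^{-d-1}e^{N_y(\eta)}<\infty.
\]
This includes all configurations of bounded density, hence all those of the lattice case, and almost every Poisson sample. The process on $\R^d$ is constructed for tempered initial data in Section \ref{ss:inf}.

\subsection{Local energy-dissipation formulation}

We briefly describe the method. Fix a large scale $L$ and give the cell $z$ a weight that decays exponentially in $|z|/L$. Let $\calF$ be the weighted relative entropy with respect to $\Pi$, \emph{minus that of the empty configuration}. Let $\calD$ be the weighted Fisher information, and $\calN$ the weighted number of occupied cells. For a tilted dynamics with Lagrangian $\calL$ we prove, up to powers of $\log L$,
\begin{equation}\label{eq:intro}
\frac{\dd}{\dd t}\calF+\calD\le4\calL+L^{-2}\calN;
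\end{equation}
see Theorem \ref{thm:edp}. The last term accounts for the transport of entropy. Detailed balance is what makes it of order $L^{-2}$ rather than $L^{-1}$.

We apply \eqref{eq:intro} to the process conditioned to keep $B(0,L/2)$ empty. There is then an interface between occupied and empty space, and isoperimetry gives $\calD\gtrsim\calN/L$, which beats the transport term. A positive $\calF$ relaxes quickly, and a negative $\calF$ requires $\calN\gtrsim-\calF$ particles. So $-\calF$ grows exponentially unless the conditioning is expensive. As $-\calF$ is bounded, the conditioning must be expensive.

The bound on boundary terms by the square root of the dissipation goes back to Holley and Stroock \cite{HS77}, and weighted local entropies were used by Fritz \cite{Fri90}. From \cite{BCMRT13} we take the idea that convergence follows from exponential moments of the distance to the nearest particle, together with functional inequalities on non-empty blocks. The new step is to obtain these moments at every density.

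\subsection{Convergence results}

Write $\|\cdot\|_U$ for the total variation distance between marginals on a set of cells $U$.

\begin{thm}[cf.\ Theorem \ref{thm:main}]\label{thm:imain}
Under Assumption \ref{assu} there are $v,\alpha,C>0$, depending only on $d,A,R$, with the following property. Let $\eta_0$ be tempered, let $z$ be an occupied cell of $\eta_0$, and let $\sfP_t$ be the law of the process at time $t$. Then
\begin{equation}\label{eq:main}
\|\sfP_t-\Pi\|_{B(z,vt)}\le Ce^{-t^\alpha}\qquad\text{for all }t\ge C\log W_z(\eta_0).
\end{equation}
\end{thm}

The linear growth of the ball is optimal, by \eqref{eq:cone} below.

\begin{cory}\label{cor:main}
Under Assumption \ref{assu} the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item For any initial law $\sfP_0$ on tempered configurations, $\sfP_t\to p\,\delta_\emptyset+(1-p)\Pi$ in total variation on bounded sets, where $p=\sfP_0(\{\emptyset\})$. In particular, these mixtures are the only stationary laws on tempered configurations.
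\item For large $\ell$, the process on non-empty configurations in a cube of side $\ell$ has worst-case mixing time between $C^{-1}\ell$ and $C\ell$.
\end{enumerate}
\end{cory}

\begin{thm}[Exponential rate]\label{thm:exp}
In the lattice case with atoms of equal mass, the right-hand side of \eqref{eq:main} can be replaced by $Ce^{-t/C}$. This applies to FA-1f for every $q\in(0,1)$ and to the biased annihilating branching process for every $\lambda>0$, in every dimension and from every non-empty configuration.
\end{thm}

\subsubsection*{\textbf{Comments}} We expect an exponential rate in the continuum as well, but prove only the stretched exponential in \eqref{eq:main}. We do not prove a shape theorem, and we do not track the dependence of $v$ on the density. The finite range of $\kappa$ is used throughout. On the other hand, Theorem \ref{thm:imain} needs no continuity, symmetry or translation invariance of the kernel.

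\subsection{Notation}

From now on $C$ and $c$ denote positive constants that depend only on $d,A,R$ and may change from line to line. A \emph{box} is a product of finite integer intervals, and its sides are counted in cells.

\medskip
\begin{tabular}{ll}
$\dist(y,\eta)$ & distance from $y$ to the nearest occupied cell\\
$\Ent(\cdot|\cdot)$, $\phi$ & relative entropy, and $\phi(s)=s\log s-s+1$\\
$\Pi[F]$ & expectation of $F$ under $\Pi$\\
$\eps_L$ & any quantity that is $O(L^{-p})$ for every $p$, uniformly in the data\\
$\calF_U,\calD_U,\calN_U$ & free energy, Fisher information, occupation, Definition \ref{defi:loc}\\
$\vartheta,\sfJ,\calL$ & expected flux, flux and Lagrangian, Section \ref{ss:chain}\\
$\calF,\calD,\calN$ & weighted functionals \eqref{eq:weighted}
\end{tabular}

\section{Particle system}\label{s:ps}

The \emph{process in a box} $\B$ is obtained from \eqref{eq:gen} by restricting $\gamma$ and $\eta$ to the cells of $\B$. It does not explode, since the birth rate is at most linear. A particle can die only if there is another one within distance $R$, so a non-empty configuration stays non-empty. All estimates below are uniform in $\B$.

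\subsection{A priori estimates}

We will often use that
\begin{equation}\label{eq:peetre}
W_y\le(1+|y-z|)^{d+1}W_z.
\end{equation}

\begin{lm}\label{lm:est}
Let $(\eta_t)$ be the process in a box $\B$, let $z\in\B$ and $T,r,K\ge1$, and set $w:=W_z(\eta_0)$.
\begin{enumerate}[label=(\roman*)]
\item $W_z(\eta_t)-Ct$ is a supermartingale, and $\E W_z(\eta_t)\le C$ for all $t\ge1$.
\item With probability at least $1-Cr^{d+1}(w+T)e^{-K}$, we have $N_y(\eta_t)\le K$ for all $y\in B(z,r)$ and $t\le T$.
\item If $z$ is occupied in $\eta_0$, then
\[
\Prob\Big(\sup_{t\le T}\dist(z,\eta_t)>r\Big)\le Cr^{d+1}(w+T)e^{-cr/T}.
\]
\item Let $(\eta_t')$ be the process in $\B\cap B(z,2r)$, started from the restriction of $\eta_0$. If $r\ge CK^2T$, the two processes can be coupled so that they agree on $B(z,r)$ up to time $T$, with probability at least $1-Cr^{d+1}(w+T)e^{-K}$.
\end{enumerate}
\end{lm}

\begin{proof}
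\emph{(i)} In the cell $y$ the birth rate is at most $A^2\sum_{y'\in B(y,R)}N_{y'}$, and the death rate is at least $A^{-1}N_y(N_y-1)$. We have $N_{y'}e^{N_y}\le N_ye^{N_y}+N_{y'}e^{N_{y'}}$, and the weights of $y$ and $y'$ are comparable. Hence
\[
QW_z\le\sum_y(1+|y-z|)^{-d-1}e^{N_y}(CN_y-cN_y^2)\le C-cW_z\log^2W_z,
\]
where the last step is Jensen's inequality for the function $s\log^2s$, which is convex on $[1,\infty)$. Localization and Fatou's lemma give the supermartingale property. They also show that $u(t):=\E W_z(\eta_t)$ satisfies $u(t)-u(s)\le\int_s^t(C-cu\log^2u)$ for all $s<t$. Since $1/(u\log^2u)$ is integrable at infinity, $u(t)\le C$ for $t\ge1$, whatever $u(0)$ is.

\emph{(ii)} This is the maximal inequality for the non-negative supermartingale $W_z(\eta_t)+C(T-t)$.

\emph{(iii)} Mark a particle in $z$. Whenever the marked particle dies, pass the mark to a particle within distance $R$. Take $K=c_0r/T$ with $c_0$ small; if $K<1$ there is nothing to prove. As long as the mark is in $B(z,r)$ and $N_y\le K$ on $B(z,r+R)$, the mark is passed at rate at most $CK$. It must be passed at least $r/R$ times to leave $B(z,r)$. The claim follows from (ii) and a Poisson tail bound.

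\emph{(iv)} Stop when one of the processes has more than $K$ particles in a cell of $B(z,2r)$. The probability that this happens is controlled by (ii). Until then, the jumps of both processes in each cell of $B(z,2r-R)$ can be generated by a common Poisson clock of rate $CK^2$ with common marks. A ring creates a disagreement only if there is already one within distance $R$. A disagreement in $B(z,r)$ therefore requires a time-ordered chain of $m=\lfloor r/R\rfloor-1$ rings, in cells at successive distances at most $R$, ending in $B(z,r)$. The expected number of such chains is at most $Cr^d(CK^2T)^m/m!\le Cr^de^{-K}$.
\end{proof}

\subsection{Infinite volume}\label{ss:inf}

Let $\eta_0$ be tempered, and start the process in $B(0,\ell)$ from its restriction. By Lemma \ref{lm:est}(iv) with $K=\log^2r$ and $r\to\infty$, the laws of these processes converge as $\ell\to\infty$, in total variation on every bounded space-time window. The limit is what we call the process on $\R^d$. It is tempered at each time by Fatou's lemma. In the lattice case it is the usual Feller process with generator \eqref{eq:gen}.

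\section{Local energy-dissipation principle}\label{s:edp}

In this section the state space is finite. Appendix \ref{s:disc} reduces the continuum case to the following class.

\begin{defi}
Let $K\ge2$. A \emph{$K$-system} is a process \eqref{eq:gen} in a box $\B$ such that $\kappa$ satisfies Assumption \ref{assu}(ii), $A^{-1}\le\gamma(\calT_z)\le A$ for $z\in\B$, and $\gamma$ consists of finitely many atoms $x$, called \emph{sites}, of masses $a_x\ge A^{-1}e^{-K}$. A configuration is \emph{$K$-bounded} if $N_z\le K$ for all $z$. A law is $K$-bounded if it is carried by such configurations.
\end{defi}

Let $\eta^x$ be $\eta$ with the state of the site $x$ flipped. This flip has rate
\[
r(\eta,x)=\kappa(x,\eta\setminus\{x\})\,r^0(\eta,x),\qquad r^0(\eta,x):=a_x1_{x\notin\eta}+1_{x\in\eta}.
\]
Both $r$ and $r^0$ are reversible for the product measure $\Pi$. Under $\Pi$ a cell is empty with probability between $e^{-A}$ and $(1+A^{-1})^{-1}$. We enlarge $R$, once and for all, so that any box with sides at least $R$ is empty with probability at most $1/2$.

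\begin{defi}\label{defi:loc}
For a law $\sfP$ and $U\subset\B$, let $f_U$ be the density of the marginal $\sfP_U$ with respect to $\Pi_U$. Let $U^+$ be the set of cells of $\B$ within distance $R$ of $U$. We introduce:
\begin{itemize}
\item the free energy $\calF_U:=\Ent(\sfP_U|\Pi_U)+\log\Pi(U\text{ empty})$, which vanishes for $\sfP=\delta_\emptyset$;
\item the expected number $\calN_U$ of occupied cells in $U$;
\item the Fisher information $\calD_U:=\sum_{z\in U}\calD_z^{U^+}$, where for $V\supset\{z\}^+$
\[
\calD_z^V:=\sum_{x\in\calT_z}\Pi\Big[1_{x\notin\eta}\,a_x\kappa(x,\eta)\Big(\sqrt{f_V(\eta^x)}-\sqrt{f_V(\eta)}\Big)^2\Big].
\]
\end{itemize}
\end{defi}

Since $(\sqrt s-\sqrt t)^2$ is jointly convex, $\calD_z^V$ is non-decreasing in $V$. The aim of this section is the following estimate.

\begin{thm}\label{thm:invade}
Let $L$ be a sufficiently large integer and $K=\lceil\log^2L\rceil$. Consider a $K$-system in a box with sides at least $L$ and $0\in\B\subset B(0,2L^2)$. From any initial configuration, the probability that both of the following hold is at most $\exp(-L^{1/4})$:
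\begin{enumerate}[label=(\alph*)]
\item $\eta_t$ is $K$-bounded and $B(0,L/2)$ is empty, for all $t\le L^{5/4}$;
\item $B(0,2L)$ is occupied for all $t\le L^{1/2}$.
\end{enumerate}
\end{thm}

The proof is given in Section \ref{ss:invade}, after the static estimates and the chain rule.

\subsection{A priori estimates}

We begin with a Poincar\'e inequality on non-empty configurations. For FA-1f sharper bounds are in \cite{BCMRT13}; a polynomial one suffices here, and follows from a standard path argument. Let $\Pi_S^*$ be $\Pi_S$ conditioned on $S$ being occupied, and let $\Var_z$ be the variance over the cell $z$.

\begin{lm}\label{lm:poinc}
For a box $S$ with at least two cells and a function $g$ of the configuration in $S$,
\[
\Var_{\Pi_S^*}(g)\le C|S|^5\calE_S(g),\qquad\calE_S(g):=\sum_{z\in S}\Pi_S\big[1_{\{z\text{ has an occupied neighbour in }S\}}\Var_zg\big].
\]
\end{lm}

\begin{proof}
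Call a \emph{$z$-pair} a sample of $\Pi_S$ together with a copy in which the cell $z$ is resampled. Put $V_z:=\Pi_S[1_{\{S\setminus\{z\}\text{ occupied}\}}\Var_zg]$.

Fix two cells $o\ne o'$. Let $\eta$ have law $\Pi_S^*$, and let $\eta'$ be an independent sample of $\Pi_S$ conditioned on both $o$ and $o'$ being occupied. Then $\Var_{\Pi_S^*}(g)\le\E(g(\eta)-g(\eta'))^2$, and the law of $(\eta,\eta')$ is at most $C\,\Pi_S\otimes\Pi_S$. If $\eta$ has an occupied cell other than $o$, replace the cells of $\eta$ by those of $\eta'$ in a fixed order that starts with $o$. Otherwise use an order that starts with $o'$. At each step some other cell is occupied, and under $\Pi_S\otimes\Pi_S$ the step at $z$ is a $z$-pair. By Cauchy--Schwarz,
\[
\Var_{\Pi_S^*}(g)\le C|S|\sum_{z\in S}V_z.
\]

It remains to show that $V_z\le C|S|^3\calE_S(g)$. For each $y\ne z$ fix a shortest path of neighbours $y=y_0,y_1,\dots,y_k,z$ in $S$. Let $E_y$ be the event that $y_0$ is occupied and $y_1,\dots,y_k$ are empty. These events cover $\{S\setminus\{z\}\text{ occupied}\}$. On $E_y$ we join the two members of a $z$-pair as follows. Fill $y_1$, fill $y_2$, empty $y_1$, fill $y_3$, empty $y_2$, and so on, until $y_k$ is filled. Here to fill a cell means to insert an independent sample conditioned to be occupied. Then change $z$, and undo the earlier steps in reverse order.

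There are at most $4|S|$ steps, and each changes a cell $y'$ that has an occupied neighbour. At most two of $y_1,\dots,y_k$ are filled at a time, and the odds of a cell being occupied are bounded above and below. So the law of each step, restricted to $E_y$, is at most $C$ times that of a $y'$-pair. By Cauchy--Schwarz, $E_y$ contributes at most $C|S|^2\calE_S(g)$ to $V_z$. Now sum over $y$.
\end{proof}

If a box $U$ has sides at least $m$, we can cut each side into intervals of length between $m$ and $2m$. We call the resulting boxes \emph{$m$-blocks}. An \emph{interface} is a pair of $m$-blocks that share a face, one empty and one occupied.

\begin{lm}\label{lm:static}
Let $\sfP$ be a $K$-bounded law, and let $U\subset\B$ be a box cut into $m$-blocks $S$, with $m\ge R$. Put $p_S:=\Pi(S\text{ empty})$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\displaystyle\Ent(\sfP_U|\Pi_U)\le\sum_S\Big(\sfP(S\text{ empty})\log\frac1{p_S}+\sfP(S\text{ occupied})\log\frac1{1-p_S}\Big)+CK^2m^{6d}\calD_U$;
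\item the expected number of interfaces is at most $Cm^{5d}\calD_U+C|U|e^{-cm}$;
\item $-\calF_U\le K\calN_U+C|U|e^{-K}$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $g=\sqrt{f_U}$. For a box $S\subset U$ we view $g$ as a function on $S$, with the other cells frozen. Tensorization of the variance bounds $\Var_zg$ by the average over the cell $z$ of $\sum_{x\in\calT_z}1_{x\notin\eta}a_x(g(\eta^x)-g(\eta))^2$. By convexity we may then replace $f_U$ by $f_{U^+}$, and the lower bound on $\kappa$ gives
\begin{equation}\label{eq:ED}
\Pi[\calE_S(g)]\le A\sum_{z\in S}\calD_z^{U^+}.
\end{equation}

\emph{(i)} Write $\Ent_\mu(h)=\mu[h\log(h/\mu[h])]$. Tensorization of the entropy gives $\Ent(\sfP_U|\Pi_U)\le\sum_S\Pi[\Ent_{\Pi_S}(g^2)]$. Splitting according to whether $S$ is empty, we find
\[
\Ent_{\Pi_S}(g^2)\le\Pi_S[g^21_{\text{empty}}]\log\frac1{p_S}+\Pi_S[g^21_{\text{occupied}}]\log\frac1{1-p_S}+\Ent_{\Pi_S^*}(g^2).
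\]
To bound the last term, normalize so that $\Pi_S^*[g^2]=1$. The function $g$ vanishes off the $K$-bounded configurations, each of which has probability at least $e^{-CK^2|S|}$. Thus $\log g^2\le CK^2|S|$. We have $\phi(s)\le C(1+\log_+s)(\sqrt s-1)^2$ and $\Pi_S^*[(g-1)^2]\le2\Var_{\Pi_S^*}(g)$. Therefore
\[
\Ent_{\Pi_S^*}(g^2)\le CK^2|S|\Var_{\Pi_S^*}(g),
\]
and we conclude by Lemma \ref{lm:poinc} and \eqref{eq:ED}.

\emph{(ii)} Let $S$ be the union of two blocks that share a face, and $E$ the event that they form an interface. Then $\Pi_S^*(E)\le Ce^{-cm}$ and
\[
\Pi_S[1_Eg^2]\le2\Var_{\Pi_S^*}(g)+2\Pi_S^*(E)\,\Pi_S[g^2].
\]
Integrate over the other cells, use Lemma \ref{lm:poinc} and \eqref{eq:ED}, and sum. Each cell belongs to at most $2d$ such unions.

\emph{(iii)} By the variational formula for the entropy,
\[
-\calF_U-K\calN_U\le\sum_{z\in U}\log\Big(1+e^{-K}\frac{\Pi(z\text{ occupied})}{\Pi(z\text{ empty})}\Big)\le C|U|e^{-K}.\qedhere
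\]
\end{proof}

\subsection{Chain rule}\label{ss:chain}

Start a $K$-system from a fixed configuration. Let $E$ be an event of positive probability which requires $\eta_t$ to lie in given sets during finitely many closed subintervals of $[0,T]$. Let $\sfP_t$ be the law of $\eta_t$ conditioned on $E$. It is continuous and piecewise analytic in $t$.

The conditioned process is a Doob transform. If $h_t(\eta)$ is the probability of meeting the requirements on $[t,T]$ given $\eta_t=\eta$, its flux is
\[
\sfJ_t(\eta,x)=\vartheta_t(\eta,x)\frac{h_t(\eta^x)}{h_t(\eta)},\qquad\text{where}\quad\vartheta_t(\eta,x):=\sfP_t(\eta)r(\eta,x).
\]
Write $\langle F\rangle_z:=\sum_{x\in\calT_z}\sum_\eta F(\eta,x)$. As in \cite{HT23}, the Lagrangian is the entropy of the flux relative to the expected flux:
\[
\calL:=\sum_{z\in\B}\calL_z,\qquad\calL_z:=\langle\vartheta\,\phi(\sfJ/\vartheta)\rangle_z.
\]
We have
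\begin{equation}\label{eq:cost}
\calI:=\int_0^T\calL\,\dd t=-\log\Prob(E),
\end{equation}
because both sides equal the relative entropy of the conditioned path law with respect to the original one.

Set $u_U(\eta,x):=\log(f_U(\eta^x)/f_U(\eta))\in[-\infty,\infty]$, with the value $0$ if both densities vanish. A marginal state whose probability vanishes on a time interval carries no flux there. Hence, for all but finitely many $t$,
\begin{equation}\label{eq:chain}
\frac{\dd}{\dd t}\calF_U=\sum_{z\in U}\langle\sfJ u_U\rangle_z.
\end{equation}
We estimate these terms with Young's inequality
\begin{equation}\label{eq:young}
\sfJ u\le\lambda\vartheta\,\phi(\sfJ/\vartheta)+\lambda\vartheta\,(e^{u/\lambda}-1),\qquad\lambda>0,
\end{equation}
taking $\lambda=2$ in the interior of $U$ and a much larger $\lambda$ near its boundary.

\begin{lm}\label{lm:terms}
Let $z\in U$.
\begin{enumerate}[label=(\roman*)]
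\item If $\{z\}^+\subset U$, then $\langle\sfJ u_U\rangle_z\le2\calL_z-2\calD_z^U$.
\item If $\sfP_t$ is $K$-bounded, then for any $L\ge K$,
\[
\langle\sfJ u_U\rangle_z\le2L\calL_z+\frac L2\calD_z^{U^+}+\frac{CK^4}L\calN_{\{z\}^+}+CK^2e^{-K}.
\]
\end{enumerate}
\end{lm}

\begin{proof}
\emph{(i)} The rates in $z$ depend only on $U$, so by reversibility
\[
\langle\vartheta(e^{u_U/2}-1)\rangle_z=\sum_{x\in\calT_z}\Pi\Big[r(\eta,x)\Big(\sqrt{f_U(\eta)f_U(\eta^x)}-f_U(\eta)\Big)\Big]=-\calD_z^U.
\]
Now use \eqref{eq:young} with $\lambda=2$.

\emph{(ii)} Let $\bar u$ be $u_U$ truncated to $[-K,K]$, so that $u_U\le\bar u+(u_U-K)_+$. On the support of $\sfP_t$ we have $\kappa\le CK$. Reversibility of $r^0$ therefore gives
\[
\langle\vartheta e^{u_U}\rangle_z\le CK\sum_{x\in\calT_z}\Pi[r^0(\eta,x)f_U(\eta^x)]=CK\sum_{x\in\calT_z}\sfP_t[r^0(\eta,x)]\le CK^2.
\]
By \eqref{eq:young} with $\lambda=1$,
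\[
\langle\sfJ(u_U-K)_+\rangle_z\le\calL_z+CK^2e^{-K}.
\]
Next we use \eqref{eq:young} with $\lambda=L$, and $e^s-1\le s+s^2$ for $|s|\le1$, to get
\[
\langle\sfJ\bar u\rangle_z\le L\calL_z+\langle\vartheta\bar u\rangle_z+\frac{K^2}L\langle\vartheta\rangle_z.
\]
The function $\bar u$ changes sign under $\eta\mapsto\eta^x$, and the rates in $z$ depend only on $U^+$. Detailed balance and Cauchy--Schwarz give
\begin{align*}
\langle\vartheta\bar u\rangle_z&=\sum_{x\in\calT_z}\Pi\big[1_{x\notin\eta}a_x\kappa(x,\eta)\big(f_{U^+}(\eta)-f_{U^+}(\eta^x)\big)\bar u(\eta,x)\big]\\
&\le K\big(2\calD_z^{U^+}\langle\vartheta\rangle_z\big)^{1/2}\le\frac L2\calD_z^{U^+}+\frac{K^2}L\langle\vartheta\rangle_z.
\end{align*}
Finally, the total jump rate in $z$ is at most $CK^2$, and it vanishes if $\{z\}^+$ is empty. Thus $\langle\vartheta\rangle_z\le CK^2\calN_{\{z\}^+}$.
\end{proof}

For $U=\B$ only the first case occurs, and we recover the global energy-dissipation inequality
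\begin{equation}\label{eq:global}
\frac{\dd}{\dd t}\Ent(\sfP_t|\Pi)+2\calD_\B\le2\calL.
\end{equation}
To localize it, take $L,K,\B$ as in Theorem \ref{thm:invade}. Put $U_0:=\emptyset$, and for $k\ge1$ put $U_k:=\B\cap B(0,kR)$ and $w_k:=L^{-1}e^{-k/L}$. For $k\ge1$ we have $U_k^+=U_{k+1}$, and
\begin{equation}\label{eq:w}
\sum_{j\ge1}w_j\le1,\qquad w_k\le2w_{k+1},\qquad Lw_k\le\min\Big\{1,\,2\sum_{j\ge k}w_{j+1}\Big\}.
\end{equation}
Define
\begin{equation}\label{eq:weighted}
\calF:=\sum_{k\ge1}w_k\calF_{U_k},\qquad\calD:=\sum_{k\ge1}w_{k+1}\calD_{U_k},\qquad\calN:=\sum_{k\ge1}w_k\calN_{U_k}.
\end{equation}

\begin{thm}[Local energy-dissipation inequality]\label{thm:edp}
If $\sfP_t$ is $K$-bounded for all $t$, then for all but finitely many $t$,
\[
\frac{\dd}{\dd t}\calF+\calD\le4\calL+CK^4L^{-2}\calN+\eps_L.
\]
\end{thm}

\begin{proof}
Multiply \eqref{eq:chain} for $U=U_k$ by $w_k$ and sum over $k$. By Lemma \ref{lm:terms}(i), the cells $z\in U_{k-1}$ contribute at most $2\calL-2\calD$ in total.

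For $z\in U_k\setminus U_{k-1}$ we use Lemma \ref{lm:terms}(ii). Each cell lies in exactly one of these shells and $Lw_k\le1$, so the Lagrangian terms add up to at most $2\calL$. By \eqref{eq:w} and the monotonicity of $\calD_z^V$ in $V$,
\[
\sum_k\frac{Lw_k}2\sum_{z\in U_k\setminus U_{k-1}}\calD_z^{U_{k+1}}\le\sum_jw_{j+1}\sum_{z\in U_j}\calD_z^{U_{j+1}}=\calD.
\]
In the same way,
\[
\sum_k\frac{w_k}L\sum_{z\in U_k\setminus U_{k-1}}\calN_{\{z\}^+}\le\frac2{L^2}\sum_jw_{j+1}\sum_{z\in U_j}\calN_{\{z\}^+}\le\frac C{L^2}\calN.
\]
The remaining terms add up to at most $C|\B|K^2e^{-K}=\eps_L$.
\end{proof}

\subsection{Invasion of an empty region}\label{ss:invade}

\begin{lm}\label{lm:compare}
Let $\sfP$ be a $K$-bounded law under which $B(0,L/2)$ is almost surely empty. Then
\[
\calF\le CK^2\calD,\qquad-\calF\le K\calN+\eps_L,\qquad\calN\le K^CL\calD+\eps_L.
\]If moreover $B(0,2L)$ is almost surely occupied, then $\calD\ge K^{-C}$.
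\end{lm}

\begin{proof}
Apply Lemma \ref{lm:static}(i) to $U_k$ with $m=R$. Since $p_S\le1/2$, the sum over blocks is at most $\sum_S\log(1/p_S)=-\log\Pi(U_k\text{ empty})$. Thus $\calF_{U_k}\le CK^2\calD_{U_k}$, which gives the first inequality. The second follows from Lemma \ref{lm:static}(iii).

For the third, the terms of $\calN$ with $kR\le L/2$ vanish, and those with $k>KL$ add up to $\eps_L$. For the other $k$, cut $U_k$ into $K$-blocks. They form a grid graph $G$ with sides at most $CL$. At least $c(L/K)^d$ blocks meet $B(0,L/4)$, and these are empty. So a fraction at least $cK^{-d}$ of all blocks is empty.

Let $O\subset G$ be the set of occupied blocks, and $Y$ the number of interfaces. Join each ordered pair of blocks by the path that adjusts the coordinates one after the other. An edge of $G$ is used by at most $CL|G|$ of these paths, so
\[
|O|\,|G\setminus O|\le CL|G|\,Y.
\]
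Hence $U_k$ has at most $(2K)^d|O|\le K^CLY$ occupied cells. By Lemma \ref{lm:static}(ii), $\calN_{U_k}\le K^CL\calD_{U_k}+\eps_L$, and we sum over $k$.

Finally, if $B(0,2L)$ is occupied, then $Y\ge1$ for $2L\le k\le3L$. For these $k$, Lemma \ref{lm:static}(ii) gives $\calD_{U_k}\ge K^{-C}$, and their total weight is at least $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invade}]
Let $E$ be the event in question, and suppose that $\Prob(E)>\exp(-L^{1/4})$. Condition on $E$, so that $\calI<L^{1/4}$ by \eqref{eq:cost}. Lemma \ref{lm:compare} applies to $\sfP_t$ at all times. For large $L$ it shows that $CK^4L^{-2}\calN\le\calD/2+\eps_L$. Theorem \ref{thm:edp} and Lemma \ref{lm:compare} then give, for some $M\le K^C$,
\[
\frac{\dd}{\dd t}\calF\le-\frac1M\max\Big\{\calF,\ -\frac{\calF}L,\ 1_{\{t\le\sqrt L\}}\Big\}+4\calL+L^{-2}.
\]
Set $X(t):=\calF(t)-4\int_0^t\calL-L^{-2}t$. Then $X\le\calF\le X+4\calI+1$, and hence
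\[
X'\le-\frac1M\max\Big\{X,\ -\frac{X+4\calI+1}L,\ 1_{\{t\le\sqrt L\}}\Big\}.
\]
We use the three bounds on successive time intervals.

The initial configuration is $K$-bounded, so $X(0)\le CK^2|\B|\le L^C$. From $X'\le-X/M$ we obtain $X(\sqrt L/2)\le1$. Next, $X'\le-1/M$ gives $X(\sqrt L)\le1-\sqrt L/(2M)$. Since $\calI<L^{1/4}$, the function $Z:=-(X+4\calI+1)$ satisfies $Z(\sqrt L)\ge1$. Finally, $Z'\ge Z/(ML)$ gives
\[
Z(L^{5/4})\ge\exp\big(L^{1/4}/(2M)\big).
\]
But $Z\le-\calF\le A|\B|\le CL^{2d}$, which is a contradiction for large $L$.
\end{proof}

\section{Convergence to equilibrium}\label{s:conv}

We return to the setting of Assumption \ref{assu}. By Section \ref{ss:inf}, Theorem \ref{thm:imain} follows from the next statement on letting $\ell\to\infty$.

\begin{thm}\label{thm:main}
There are $v,\alpha,C>0$ with the following property. Let $\sfP_t$ be the law of the process in a cube $\B$ of side $\ell$, started from a configuration $\eta_0$ in which the cell $z$ is occupied. Then
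\[
\|\sfP_t-\Pi\|_{\B\cap B(z,vt)}\le Ce^{-t^\alpha}\qquad\text{for }\ C\log W_z(\eta_0)\le t\le\ell^2.
\]
\end{thm}

In Section \ref{ss:holes} we iterate Theorem \ref{thm:invade} at one fixed scale to control empty regions of all sizes. The proofs are completed in Section \ref{ss:proofs}.

\subsection{Uniform estimates}\label{ss:holes}

In this subsection $K=\lceil\log^2L\rceil$ and $T=1+L^{5/4}$, and the process lives in a box $\B$ with sides at least $L$.

\begin{lm}\label{lm:step}
Let $z$ be occupied in $\eta_0$, with $W_z(\eta_0)\le e^{K/2}$, and let $y\in\B\cap B(z,L)$. The probability that $B(y,L/2)$ is empty throughout $[1,T]$ is $\eps_L$.
\end{lm}

\begin{proof}
By \eqref{eq:peetre} and Lemma \ref{lm:est}(iv), we may replace $\B$ by $\B\cap B(y,2L^2)$ at a cost of $\eps_L$. In this box the initial configuration is $K$-bounded. By Lemma \ref{lm:est}(ii) and (iii), outside probability $\eps_L$ the process is $K$-bounded on $[0,T]$ and $B(y,2L)$ is occupied on $[0,1+\sqrt L]$. Lemma \ref{lm:disc} replaces the process by a random $K$-system, again at a cost of $\eps_L$. Condition on this system and on its state at time $1$, and apply Theorem \ref{thm:invade} with origin $y$.
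\end{proof}

\begin{thm}\label{thm:holes}
There are $L,\theta,\beta,C>0$ such that, in every box $\B$ with sides at least $L$, for every occupied cell $z$ of $\eta_0$, every $y\in\B$ and every $t\ge1$,
\[
\E\sup_{t/2\le s\le t}e^{\theta\dist(y,\eta_s)}\le Ct\Big(1+W_z(\eta_0)^{1/2}e^{\theta|y-z|-\beta t}\Big).
\]
\end{thm}

\begin{proof}
Put $\theta=L^{-2}$. We define stopping times $t_k$ and cells $z_k$ that are occupied at time $t_k$, starting from $t_0=0$ and $z_0=z$. Write $d_k:=|z_k-y|$, and choose $y_k\in\B\cap B(z_k,L)$ with $|y_k-y|=(d_k-L)_+$.

Step $k$ \emph{succeeds} if $B(y_k,L/2)$ is occupied at some time in $[t_k+1,t_k+T]$. In that case let $t_{k+1}$ be the first such time, and let $z_{k+1}$ be an occupied cell of that ball. Then
\begin{equation}\label{eq:success}
d_{k+1}\le\max\{d_k-L/2,\ L/2\}.
\end{equation}
Otherwise let $t_{k+1}=t_k+T$, and let $z_{k+1}$ be an occupied cell nearest to $z_k$. In both cases
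\[
|z_{k+1}-z_k|\le\Delta_k:=2L+\sup_{t_k\le s\le t_k+T}\dist(z_k,\eta_s).
\]
Since Lemma \ref{lm:step} requires a bound on the local density, we use the Lyapunov function
\[
\Psi_k:=e^{\theta d_k}V_k,\qquad V_k:=1+e^{-K/8}W_{z_k}(\eta_{t_k})^{1/2}.
\]
Let $\E_k$ be the expectation given the past at time $t_k$. We claim that for large $L$,
\begin{equation}\label{eq:drift}
\E_k\Psi_{k+1}\le\Big(1-\frac1{4L}\Big)\Psi_k+2,\qquad\E_ke^{\theta\Delta_k}\le3V_k.
\end{equation}

Put $w:=W_{z_k}(\eta_{t_k})$. By Lemma \ref{lm:est}(iii), the conditional probability of $\{\Delta_k>2L+r\}$ is at most $CT^{d+2}we^{-cr/T}$. As $\theta T\le2L^{-3/4}$, integrating this tail gives
\begin{equation}\label{eq:Delta}
\E_ke^{3\theta\Delta_k}\le2w^{1/\sqrt L}\le2w^{1/8}.
\end{equation}
Since $t_{k+1}\ge t_k+1$, Lemma \ref{lm:est}(i) gives $\E_kW_{z_k}(\eta_{t_{k+1}})\le CT$. Also $(1+\Delta_k)^{d+1}\le L^Ce^{\theta\Delta_k}$. So \eqref{eq:peetre}, Cauchy--Schwarz and \eqref{eq:Delta} yield
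\begin{equation}\label{eq:V}
\E_k\big[e^{\theta\Delta_k}(V_{k+1}-1)\big]\le L^Ce^{-K/8}w^{1/16}.
\end{equation}

Suppose first that $w\le e^{K/2}$. Then \eqref{eq:V} is $\eps_L$ and $\E_ke^{3\theta\Delta_k}\le3$. By Lemma \ref{lm:step} the step fails with probability $\eps_L$. Using \eqref{eq:success} on success and Cauchy--Schwarz on failure,
\[
\E_k\Psi_{k+1}\le e^{\theta d_k}\big(e^{-1/(2L)}+\eps_L\big)+2.
\]
Suppose next that $w>e^{K/2}$. Then $V_k\ge w^{1/4}$, while \eqref{eq:Delta} and \eqref{eq:V} give $\E_k\Psi_{k+1}\le3w^{1/8}e^{\theta d_k}\le\Psi_k/2$. In both cases \eqref{eq:drift} follows.

We now fix $L$. By \eqref{eq:drift}, $\E\Psi_k\le8L+e^{-k/(4L)}\Psi_0$. Every $s\in[t/2,t]$ lies in some $[t_k,t_{k+1}]$ with $t/(2T)-1\le k\le t$, and there $\dist(y,\eta_s)\le d_k+\Delta_k$. Summing $\E e^{\theta(d_k+\Delta_k)}\le3\E\Psi_k$ over these $k$ proves the theorem, with $\beta=1/(8LT)$.
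\end{proof}

\subsection{Proof of main results}\label{ss:proofs}

From now on $v:=\beta/(4\theta)$, and $b>0$ is a sufficiently small constant. If $\log W_z(\eta_0)\le\beta t$, then Theorem \ref{thm:holes} gives
\begin{equation}\label{eq:holes}
\E\sup_{t/2\le s\le t}e^{\theta\dist(y,\eta_s)}\le Ct\qquad\text{for all }y\in\B\cap B(z,2vt).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $t$ is large. Put $K:=\lceil t^b\rceil$ and $s:=\sqrt t$, and let $\delta_t$ denote any quantity bounded by $t^Ce^{-cK}$. The box $\B':=\B\cap B(z,2vt)$ has sides at least $\sqrt t$. Cut it into $K$-blocks.

Let $\zeta$ be the restriction of $\eta_{t-s}$ to $\B'$. By \eqref{eq:holes} and Lemma \ref{lm:est}(i), outside probability $\delta_t$ it has no empty block and $W_z(\eta_{t-s})\le e^{K/2}$. In particular $\zeta$ is then $K$-bounded. By Lemma \ref{lm:est}(iv) we may run the process in $\B'$ from $\zeta$ during the remaining time $s$, at a cost of $\delta_t$. It therefore suffices to show, for each such $\zeta$, that this process is within $\delta_t$ of $\Pi$ at time $s$.

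Every cell of $\B'$ is within distance $2K$ of a particle of $\zeta$, and $K\ll s$. We apply Theorem \ref{thm:holes} and Lemma \ref{lm:est}(ii) in $\B'$. Outside probability $\delta_t$, the process is $K$-bounded on $[0,s]$ and has no empty block on $[s/2,s]$. By Lemma \ref{lm:disc} we may replace it by a random $K$-system, with equilibrium $\Pi'$, at a further cost of $\delta_t$.

Condition on this system and on its state at time $s/2$. Let $E$ be the event that it is $K$-bounded and has no empty block on $[s/2,s]$. Let $p$ be the conditional probability of $E^c$, so that $\E p\le\delta_t$. Suppose that $p\le1/2$. Condition further on $E$, and let $H(u)$ be the entropy of the law at time $u$ relative to $\Pi'$. Then $\calI\le2p$ by \eqref{eq:cost}. As no block is empty, Lemma \ref{lm:static}(i) gives $H\le\delta_t+K^C\calD_{\B'}$. By \eqref{eq:global} and Gronwall's inequality,
\[
H(s)\le H(s/2)e^{-s/K^C}+\delta_t+2\calI\le\delta_t+4p.
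\]
Here we used $H(s/2)\le t^C$ and chose $b$ so that $K^{C+1}\le s$.

By Pinsker's inequality, without the conditioning on $E$ the law at time $s$ is within $C\sqrt p+\delta_t$ of $\Pi'$. This bound is trivial if $p>1/2$. We average it, using Jensen's inequality and Lemma \ref{lm:disc}(ii). The total error is $\delta_t$, which proves the theorem with $\alpha=b/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (i) follows from Theorem \ref{thm:imain} by dominated convergence.

For (ii), note that the equilibrium in the cube is $\Pi$ conditioned to be non-empty, which is within $e^{-c\ell}$ of $\Pi$. From any initial state, Lemma \ref{lm:est}(i) and \eqref{eq:peetre} give $\max_{z\in\B}W_z(\eta_1)\le\ell^{d+2}$ with probability at least $1-C/\ell$. The upper bound follows from Theorem \ref{thm:main} with $t=\ell/v$.

For the lower bound, start from one particle in a cell $z$. The function $F=\sum_ye^{|y-z|}N_y$ satisfies $QF\le CF$, so
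\begin{equation}\label{eq:cone}
\Prob\big(\eta_t\text{ has a particle outside }B(z,r)\big)\le e^{Ct-r}.
\end{equation}
Take $z$ in a corner of the cube, $r=\ell/2$ and $t\le c\ell$. The event in \eqref{eq:cone} then has probability tending to zero, while its equilibrium probability tends to one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
We use one external result: FA-1f on $\Z^d$ has a positive spectral gap in $L^2(\Pi)$ for every $q\in(0,1)$ \cite{CMRT08}. By the lower bound on $\kappa$, so does our process. In this proof constants may also depend on the gap, and $t$ is large. Note that $W_z\le C$, that the process in any box is a $2$-system, and that \eqref{eq:holes} extends to $\Z^d$ by Fatou's lemma.

Let $F$ depend only on $B(z,vt)$, with $|F|\le1$, and put $\B':=B(z,2vt)$. The rates are bounded, so the proof of Lemma \ref{lm:est}(iv) gives a $\delta\in(0,1/4)$ with the following property. From any configuration, the processes in $\Z^d$ and in $\B'$ agree on $B(z,vt)$ for a time $2\delta t$, outside probability $e^{-ct}$.

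Let $G(\eta)$ be the expectation of $F$ at time $\delta t$ for the process in $\B'$ started from $\eta$. By the spectral gap, $\|G-\Pi[F]\|_{L^2(\Pi)}\le e^{-2c_1t}$ for some $c_1>0$. Hence
\[
\Pi(\calA)\le e^{-2c_1t},\qquad\text{where}\quad\calA:=\{|G-\Pi[F]|>e^{-c_1t}\}.
\]
Let $\eta'$ be the process in $\B'$ started from the restriction of $\eta_{t-2\delta t}$. It suffices to prove that $\Prob(\eta'_{\delta t}\in\calA)\le e^{-ct}$.

Put $\Xi(\eta):=\max_{y\in\B'}e^{\theta\dist(y,\eta)}$. By \eqref{eq:holes}, outside probability $e^{-ct}$ every ball of radius $\beta\delta t/(8\theta)$ in $\B'$ is occupied at time $t-2\delta t$. So we may fix $\eta_0'$ with $X_0:=\Xi(\eta'_0)\le e^{\beta\delta t/4}$. Let $s:=t^b$ and $m:=\lfloor\delta t/s\rfloor$. For $1\le i\le m$, let $X_i$ be the supremum of $\Xi(\eta'_u)$ over $u\in I_i:=[(i-\frac12)s,is]$.

Call $i$ \emph{good} if $X_i\le e^{\beta s}$, and \emph{bad} otherwise. Given the past at time $is$, Theorem \ref{thm:holes} bounds the expectation of $X_{i+1}$ by
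\[
t^C(1+e^{-\beta s}X_i)\le2t^Ce^{-\beta s1_{\{i\text{ bad}\}}}X_i.
\]
Since $X_m\ge1$, the probability that fewer than $\sqrt t$ of the indices $1,\dots,m-1$ are good is at most
\[
X_0(2t^C)^me^{-\beta s(m-1-\sqrt t)}\le e^{-\beta\delta t/2}.
\]

Now fix a set of $\lceil\sqrt t\rceil$ indices. Let $E$ be the event that they are all good and that $\eta'_{\delta t}\in\calA$. If $\Prob(E)>0$, condition on $E$, and let $H(u)$ be the entropy of the law at time $u$ relative to $\Pi$. On the chosen intervals $I_i$ no $\lceil Cs\rceil$-block is empty, so there $H\le1+s^C\calD_{\B'}$ by Lemma \ref{lm:static}(i).

By \eqref{eq:global}, the function $Y(u):=H(u)-1-2\int_0^u\calL$ is non-increasing, and $Y'\le-s^{-C}Y$ on these intervals. Their total length is at least $\sqrt t$, and $Y(0)\le Ct^d$. For small $b$ it follows that $Y(\delta t)\le1$. As the law at time $\delta t$ is carried by $\calA$,
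\[
2c_1t\le-\log\Pi(\calA)\le H(\delta t)\le2+2\calI.
\]
Thus $\Prob(E)\le e^{1-c_1t}$ by \eqref{eq:cost}. There are at most $t^{\lceil\sqrt t\rceil}$ choices for the set of indices, and a union bound completes the proof.
\end{proof}

\appendix

\section{Reduction to finitely many sites}\label{s:disc}

In the continuum a deterministic configuration has infinite entropy, and the entropy of a block is not controlled by its Fisher information. A regular grid would not help, because $\kappa$ is only measurable. Instead we sample the sites at random and leave $\kappa$ unchanged.

\begin{lm}\label{lm:disc}
Let $\B$ be a box, $K\ge2$, $T\ge1$, and let $\eta_0$ be a $K$-bounded configuration in $\B$. There is a random $K$-system, with equilibrium $\Pi'$, whose sites include the particles of $\eta_0$. After averaging over this system, the following pairs of laws are within $C|\B|K^2T^2e^{-K}$ in total variation:
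\begin{enumerate}[label=(\roman*)]
\item those of the original process and of the $K$-system on $[0,T]$, both started from $\eta_0$ and stopped when they first fail to be $K$-bounded;
\item the marginal of $\Pi$ on $\B$, and $\Pi'$.
\end{enumerate}
\end{lm}

\begin{proof}
In the lattice case the process is already a $K$-system. In the continuum case, place $M:=\lfloor e^K\rfloor$ sites in each cell $z$. They consist of the particles of $\eta_0$ in that cell, completed by independent samples from the normalized restriction $\gamma_z$ of $\gamma$ to $\calT_z$. They are almost surely distinct. Give each of them the mass $\gamma(\calT_z)/M$.

\emph{(i)} Until the stopping time, $\kappa\le\bar\kappa:=A(2R+1)^dK$. In both processes, births in $z$ can thus be generated by proposing positions $x$ at rate $\bar\kappa\gamma(\calT_z)$, and accepting an unoccupied $x$ with probability $\kappa(x,\eta)/\bar\kappa$. In the original process the proposals are independent samples from $\gamma_z$. In the $K$-system they are uniformly chosen sites.

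The number $P$ of proposals in $z$ satisfies $\E P^2\le CK^2T^2$. So the probability that a site is proposed twice, or that a site of $\eta_0$ is proposed, is at most $\E(P^2+KP)/M\le CK^2T^2e^{-K}$. If neither happens, the proposed positions are independent samples from $\gamma_z$ in the $K$-system too. Deaths follow the same rule in both processes, so we can couple them to be identical. Now sum over $z$.

\emph{(ii)} Under $\Pi'$ the number of particles in $z$ is binomial, and its law is within $C/M$ of the Poisson law of mean $\gamma(\calT_z)$. The probability that a site of $\eta_0$ in $z$ is occupied is at most $CK/M$. Otherwise the particles in $z$ are independent samples from $\gamma_z$. Summing over $z$ gives the claim.
\end{proof}

\begin{thebibliography}{BCMRT13}

\bibitem[BD07]{BD07} M.~Birkner and A.~Depperschmidt. Survival and complete convergence for a spatial branching system with local regulation. \emph{Ann. Appl. Probab.} 17, 2007.

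\bibitem[BCMRT13]{BCMRT13} O.~Blondel, N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli. Fredrickson--Andersen one spin facilitated model out of equilibrium. \emph{Markov Process. Related Fields} 19, 2013.

\bibitem[BDT19]{BDT19} O.~Blondel, A.~Deshayes and C.~Toninelli. Front evolution of the Fredrickson--Andersen one spin facilitated model. \emph{Electron. J. Probab.} 24, 2019.

\bibitem[BP97]{BP97} B.~Bolker and S.~W. Pacala. Using moment equations to understand stochastically driven spatial pattern formation in ecological systems. \emph{Theor. Popul. Biol.} 52, 1997.

\bibitem[CMRT08]{CMRT08} N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli. Kinetically constrained spin models. \emph{Probab. Theory Related Fields} 140, 2008.

\bibitem[DL00]{DL00} U.~Dieckmann and R.~Law. Relaxation projections and the method of moments. In \emph{The Geometry of Ecological Interactions}. Cambridge University Press, 2000.

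\bibitem[Eth04]{Eth04} A.~M. Etheridge. Survival and extinction in a locally regulated population. \emph{Ann. Appl. Probab.} 14, 2004.

\bibitem[FM04]{FM04} N.~Fournier and S.~M\'el\'eard. A microscopic probabilistic description of a locally regulated population and macroscopic approximations. \emph{Ann. Appl. Probab.} 14, 2004.

\bibitem[FA84]{FA84} G.~H. Fredrickson and H.~C. Andersen. Kinetic Ising model of the glass transition. \emph{Phys. Rev. Lett.} 53, 1984.

\bibitem[Fri90]{Fri90} J.~Fritz. On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolau--Varadhan. \emph{Comm. Math. Phys.} 133, 1990.

\bibitem[HaT24]{HaT24} I.~Hartarsky and F.~Toninelli. Kinetically constrained models out of equilibrium. \emph{Probab. Math. Phys.} 5, 2024.

\bibitem[HHT24]{HHT24} J.~Hoeksema, A.~Hraivoronska and O.~Tse. Large population limit of interacting population dynamics via generalized gradient structures. arXiv:2406.05894, 2024.

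\bibitem[HT23]{HT23} J.~Hoeksema and O.~Tse. Generalized gradient structures for measure-valued population dynamics and their large-population limit. \emph{Calc. Var. Partial Differential Equations} 62, 2023. arXiv:2207.00853.

\bibitem[HS77]{HS77} R.~A. Holley and D.~W. Stroock. In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. \emph{Comm. Math. Phys.} 55, 1977.

\bibitem[MP24]{MP24} P.~Maillard and S.~Penington. Branching random walk with non-local competition. \emph{J. Lond. Math. Soc.} 109, 2024.

\bibitem[MST25]{MST25} F.~Martinelli, A.~Shapira and C.~Toninelli. Long time behaviour of one facilitated kinetically constrained models: results and open problems. arXiv preprint, 2025.

\bibitem[MV19]{MV19} T.~Mountford and G.~Valle. Exponential convergence for the Fredrickson--Andersen one-spin facilitated model. \emph{J. Theoret. Probab.} 32, 2019.

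\bibitem[NS93]{NS93} C.~Neuhauser and A.~Sudbury. The biased annihilating branching process. \emph{Adv. in Appl. Probab.} 25, 1993.

\end{thebibliography}

\end{document}
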